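\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\R{\mathbf R}\def\F{\mathbf F}\def\T{\mathbf T}
\def\E{\mathbb E}\def\PP{\mathbb P}
\def\cA{\mathcal A}\def\cG{\mathcal G}\def\cO{\mathcal O}\def\cE{\mathcal E}\def\cV{\mathcal V}
\def\fa{\mathfrak a}\def\fc{\mathfrak c}\def\fe{\mathfrak e}\def\fp{\mathfrak p}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\spn}{span}

\begin{document}
\title{Quadratic forms in 6 prime variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic for the number of prime solutions of $Q(x_1,\dots,x_6)=N$ whenever the principal minors of the integral quadratic form $Q$ are nonzero. This covers every positive definite form in six variables.

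The prime weights are removed by the Cauchy--Schwarz inequality, applied along rational rotations of the quadric. In six variables this makes progress only when the first rotation comes from a sparse two-parameter family. We show that a weighted graph formed by these rotations is almost positive semidefinite. To do so we realise it as a random induced subgraph of a symplectic orthogonality graph on quaternions whose norms have many prime factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an integral quadratic form $Q$ in six variables, with bilinear form $\langle x,y\rangle:=Q(x+y)-Q(x)-Q(y)$. Our subject is the set of points with prime coordinates on
\[ V:=\{x\in\Z^6:Q(x)=N\}. \]
Call $Q$ \emph{strongly regular} if its restriction to every coordinate subspace is nondegenerate, that is, if no principal minor of its matrix vanishes. This is a Zariski-open condition, and all definite forms satisfy it.

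\begin{theorem}\label{main}
Let $Q$ be a strongly regular form in six variables. For every $A>0$, and uniformly in $N\in\Z$,
\[ \sum_{x\in V\cap[X]^6}\Lambda(x_1)\cdots\Lambda(x_6)=\beta_\infty\prod_p\beta_p\cdot X^4+O_{A,Q}(X^4\log^{-A}X), \]
where
\begin{align*}
\beta_p&:=\lim_{k\to\infty}p^{-5k}(1-1/p)^{-6}\,\#\{x\in((\Z/p^k\Z)^*)^6:Q(x)\equiv N\},\\
\beta_\infty&:=\lim_{\delta\to0}\frac1{2\delta}\operatorname{vol}\{u\in[0,1]^6:|Q(u)-N/X^2|\le\delta\}.
\end{align*}
\end{theorem}

Diagonal forms are covered by Hua's work \cite{hua}. For the others we prove a statement in which primes play no part. Given $f:[X]\to\R$, put
\[ \|f\|_u:=\sup_\theta\Big|\frac1X\sum_{n\le X}f(n)e(\theta n)\Big|. \]

\begin{theorem}\label{gvn}
Let $Q$ be strongly regular and not diagonal, and let $A\ge1$. For all $f_1,\dots,f_6:[X]\to[-1,1]$,
\[ \sum_{x\in V}f_1(x_1)\cdots f_6(x_6)\ll_{A,Q}X^4\Big(\log^{-A}X+e^{(\log\log X)^{11}}\min_i\|f_i\|_u^{1/8}\Big). \]
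\end{theorem}

Quadratic phases show that diagonal forms must be excluded here. The theorem also shows that proper prime powers make a negligible contribution in Theorem \ref{main}.
\medskip

\emph{Previous results.} The asymptotic formula is expected to hold from five variables onwards, as it does in the diagonal case. Liu \cite{liu} proved it for a wide class of forms in ten variables, and Zhao \cite{zhao} for all forms of rank at least nine. Green \cite{green} reached generic forms in eight variables using the Weil representation. Dobrowolski \cite{dob} and Kowalska \cite{kow} treated forms of small off-diagonal rank. Most recently, Pei \cite{pei} obtained the formula for a Zariski-open set of forms in seven variables.

Closest in method is the proof by Green and Peluse \cite{gp} that every large $N\equiv4\pmod{24}$ is a sum of four squares of primes; see also \cite{dllsz}. They prove a generalised von Neumann theorem by applying Cauchy--Schwarz along rational rotations of a coordinate plane. Enough such rotations exist only at atypical solutions, so their method gives no asymptotic. We use rotations of three-dimensional subspaces, which are plentiful at almost every solution. Moving points of a ternary quadric by quaternions goes back to Linnik \cite{linnik}.
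\medskip

\emph{What remains open.} We do not reach five variables, where the process described in Section \ref{outline} does not terminate. Nor do we treat forms with a vanishing principal minor.
\medskip

\emph{Notation.} We write $[X]=\{1,\dots,X\}$, $e(t)=e^{2\pi it}$ and $\T=\R/\Z$. Implied constants may depend on $Q$, and $X$ is large in terms of $Q$ and $A$. Functions are extended by zero outside their domains. The height of a rational vector or matrix is the largest absolute value of a numerator or denominator in it. For $Q(h)\neq0$, the reflection in $h$ is $\tau_hx:=x-\langle h,x\rangle h/Q(h)$. If $U\le\Q^6$ is nondegenerate then $\SO(U)$ acts trivially on $U^\perp$. For vectors $\|\cdot\|$ is the unnormalised $\ell^2$ norm, and for matrices it is the operator norm. We write $K\succeq K'$ if $K-K'$ is positive semidefinite.

\section{Outline of the argument}\label{outline}

Consider a sum over $V$ weighted by arbitrary functions of $m$ linear forms. Any three of the forms vanish on a three-dimensional space $U$, so the corresponding functions are invariant under $\SO(U)$. A typical point of $V$ has many integral images under elements of $\SO(U)$ of small height. Cauchy--Schwarz therefore removes these three functions and duplicates the rest, replacing $m$ by $2(m-3)$. At $m=6$ nothing is gained.

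Suppose, however, that $U$ is spanned by the basis vectors $e_1,e_2,e_3$, and that the rotation relating the two copies has the shape $\tau_{e_3}\tau_h$. Then four of the six new forms span a space of dimension only three, and the next step removes all four. The number of functions becomes $6\to6\to4\to2$, and the circle method finishes the proof. Section \ref{sec4} gives the details.

The difficulty is to restrict the first step to such rotations. Parametrise $\SO(U)$ by quaternions $\alpha\in\Z^4$. The relative rotation of $\alpha$ and $\alpha'$ has the required shape when $\omega(\alpha,\alpha')=0$, where $\omega$ is a symplectic form. We thus need a matrix which is supported on distinct orthogonal pairs and is almost positive semidefinite. It must be indexed by the quaternions that keep a given point $z\in V$ integral, and a quaternion of norm $n$ does this with probability about $1/n$. Three observations combine to produce it.

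First, on the set of \emph{all} quaternions of a given size such a matrix exists, since isotropic planes are cliques (Section \ref{sec7}).

Second, if each norm has one large prime factor then $z$ makes independent selections at different large primes. Passing to a random principal submatrix almost preserves positivity, provided that the degrees stay large (Section \ref{sec6}, following \cite{rv,tropp}). This is so even though the cliques themselves do not survive.

Third, the degrees after selection are $O(1)$ if the norms are prime. We therefore give each norm $r$ further small prime factors, and join two quaternions when they share $r-s$ of these. Each vertex then lies in $\binom rs$ graphs of the previous kind, and the degrees become large. The same mechanism produces large GCD sums with exponent $1/2$ (compare \cite{gal,sound}), and the graph resembles a Kikuchi graph \cite{wem}. Section \ref{sec8} shows that the small primes do not spoil positivity.

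\section{The quadric and the main term}

For compact open $E\subset\Z_p^6$ let
\[ \sigma_p(E):=\lim_{k\to\infty}p^{-5k}\#\{x\in E\bmod p^k:Q(x)\equiv N\}, \]
and let $\sigma:=\prod_p\sigma_p$. For a box $\mathcal R$, define $\sigma_\infty(\mathcal R)$ like $\beta_\infty$, with $\mathcal R$ in place of $[0,1]^6$.

\begin{lemma}\label{count}
There is $c>0$ such that, for every box $\mathcal R\subset[-1,1]^6$ and every union $E$ of residue classes modulo $m$,
\[ \#(V\cap X\mathcal R\cap E)=\sigma_\infty(\mathcal R)\sigma(E)X^4+O(m^{O(1)}X^{4-c}). \]
Both densities are $O(1)$, and all estimates are uniform in $N$.
\end{lemma}

\begin{proof}
This is the classical circle method \cite{birch}. Let $(a,q)=1$, $q\le X$ and $|\beta|\le1/qX$. One Weyl differencing bounds the exponential sum over a residue class in $X\mathcal R$, at the point $a/q+\beta$, by $m^{O(1)}X^{6+\varepsilon}(q+qX^2|\beta|)^{-3}$. The arcs with $q+qX^2|\beta|>X^{2c}$ are therefore acceptable. The others give the main term in the usual way. The singular series and integral converge absolutely by the same differencing.
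\end{proof}

Let $M$ be a fixed integer divisible by $2\det(\langle e_i,e_j\rangle)$ and by all small primes. Call $p$ \emph{good} if $p\nmid M$. For good $p$, each nonzero solution of $Q(x)\equiv N\pmod p$ has $\sigma_p$-mass $p^{-5}$, the class of $0$ has mass $O(p^{-4})$, and the total mass is $1+O(p^{-2})$. Let $\PP$ be the product over good $p$ of the normalised measures $\sigma_p$, and let $\E$ be the corresponding expectation.

Modulo a good prime, $Q$ has rank at least $4$ on every hyperplane and rank at least $2$ on every subspace of codimension two. Hence, for a subspace $\mathsf H\le\F_p^6$,
\begin{equation}\label{prob}
\PP(x\bmod p\in\mathsf H)=\begin{cases}p^{-1}+O(p^{-2})&\text{if }\dim\mathsf H=5,\\ O(p^{-2})&\text{if }\dim\mathsf H=4.\end{cases}
\end{equation}
Suppose that $\Psi\ge0$ is a sum of $X^{o(1)}$ functions of size $X^{o(1)}$, each periodic to a modulus of size $X^{o(1)}$ composed of good primes. Lemma \ref{count} gives
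\begin{equation}\label{transfer}
\sum_{x\in V\cap[-X,X]^6}\Psi(x)\ll X^4\,\E\Psi+X^{4-c/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{gvn}]
We may assume that $Q$ is not diagonal. Put $z_0:=\exp(\log^{1/10}X)$ and
\[ \Lambda_0(n):=\prod_{p<z_0}\frac p{p-1}1_{p\nmid n},\qquad\Lambda^\sharp(n):=\Lambda_0(n)\big(1-n^{\beta-1}\chi(n)\big). \]
Here $\chi$ is the real primitive character, of conductor $q_0<z_0$, whose $L$-function has a real zero $\beta>1-c/\log z_0$. If there is no such character, the term is omitted. Tao and Ter\"av\"ainen \cite[Theorem 2.7]{tt} show that $\|\Lambda-\Lambda^\sharp\|_u\ll\exp(-\log^{1/20}X)$. Both functions are $O(\log X)$, so six applications of Theorem \ref{gvn} replace $\Lambda$ by $\Lambda^\sharp$.

For $I\subset[6]$ put $\chi_I(x):=\prod_{i\in I}\chi(x_i)$. In each class modulo $Mq_0$, apply the fundamental lemma of the sieve \cite[Chapter 6]{ik} to $x_1\cdots x_6$. The sieve has bounded dimension by \eqref{prob}, and Lemma \ref{count} gives a level of distribution which is a fixed power of $X$. For boxes $\mathcal R\subset(0,1]^6$ we obtain
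\[ \sum_{x\in V\cap X\mathcal R}\Lambda_0^{\otimes6}(x)\chi_I(x)=\sigma_\infty(\mathcal R)X^4\int\Lambda_0^{\otimes6}\chi_I\,d\sigma+O\big(X^4e^{-\sqrt{\log X}}\big). \]

For large $p$, a coordinate subspace of $\F_p^6$ of dimension $d$ contains $p^{d-1}+O(p^{d/2})$ solutions. Inclusion--exclusion gives $\beta_p=1+O(p^{-2})$. Thus for $I=\emptyset$ the integral is $\prod_p\beta_p+O(1/z_0)$.

If $i\in I$ then $\prod_{j\in I}x_j$ vanishes to order one along the irreducible divisor $x_i=0$ of the quadric. The double cover $t^2=\prod_{j\in I}x_j$ is therefore geometrically irreducible. By the Lang--Weil bound, the local factor at each $p\mid q_0$ is $O(p^{-1/2})$. The integral is then $O(q_0^{-1/3})$, which is $O_A(\log^{-A}X)$ by Siegel's theorem. Partial summation handles the monotone factors $x_i^{\beta-1}$.
\end{proof}

\section{Eliminating functions}\label{sec4}

In this section we reduce Theorem \ref{gvn} to Proposition \ref{special} below. Let $C_0$ be a large constant. A \emph{weight of complexity $H$} is a function $w:\Z^6\to[0,1]$, supported in $[-C_0X,C_0X]^6$, with $\|\hat w\|_{L^1(\T^6)}\le H$. For $\lambda\in\Q^6$ write $f[\lambda](x):=f(\langle\lambda,x\rangle)$. In the next two lemmas we assume that $\log X\le H\le\exp(\sqrt{\log X})$ and that $w$ is a weight of complexity $H$.

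\begin{lemma}\label{generic}
Let $U\le\Q^6$ be a nondegenerate three-dimensional space with a basis of height at most $H$. Let $\mathcal Z\subsetneq\SO(U)$ be a closed subvariety of bounded degree. Let $G,\Phi:\Q^6\to[-1,1]$, with $G$ invariant under translation by $U$. Then there are $\gamma\in\SO(U)\setminus\mathcal Z$ of height $H^{O(1)}$ and a weight $w'$ of complexity $H^2$ such that
\[ \sum_{x\in V}w(x)G(x)\Phi(x)\ll\frac{X^4}H+H^{O(1)}X^2\Big|\sum_{x\in V}w'(x)\Phi(x)\Phi(\gamma^{-1}x)\Big|^{1/2}. \]
\end{lemma}

\begin{proof}
Identify $U\cap\Z^6$ with $\Z^3$ using a basis of height $H^{O(1)}$, with Gram determinant $d_0$. Choose a primitive $g_0\in\Z^3$ with bounded coordinates and $Q(g_0)\ne0$. Put $m:=|Md_0Q(g_0)^3|$. Let $P:=H^C$ and $L:=\lceil P^{C'}\rceil$, where $C'$ is a large absolute constant and $C$ is large. Until the last sentence of the proof, exponents $O(1)$ do not depend on $C$.

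Consider the vectors $g=g_0+m(Lg_0+v)$ with $v\in\Z^3$ and $|v|\le L/H^{C''}$. Here $C''=O(1)$ is chosen so that $n(g):=Q(g)/Q(g_0)\asymp(mL)^2$. The number $n(g)$ is an integer congruent to $1$ modulo $m/Q(g_0)$, so it is coprime to $m$. It follows that $\rho_g:=\tau_{g_0}\tau_g=1+\tau_{g_0}(\tau_g-\tau_{g_0})$ preserves $\Z_p^6$ for $p\mid m$. Its entries have size $H^{O(1)}$. If $n(g)$ is squarefree and $x\in\Z^6$, then $\rho_gx\in\Z^6$ exactly on the event
\[ \mathsf E_g:=\{x:n(g)\mid\langle g,x\rangle\}. \]

Let $\mathcal F$ be the set of these $g$ for which $n(g)$ is squarefree and has no prime factor up to $P$. Diagonalising $Q|_U$ and using the divisor bound, we see that $n$ takes each value $O(H^{O(1)}L^{1+\varepsilon})$ times. So at most $L^3P^{-1/2}$ vectors have $n(g)$ divisible by a given prime $p>P$. The same bound holds for the number with $n(g)$ divisible by the square of some prime $p>P$. A prime $p\nmid m$ divides $n(g)$ with density $1/p$, so the fundamental lemma gives $|\mathcal F|\gg L^3H^{-O(1)}$.

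For $g\in\mathcal F$, the number $n(g)$ has $O(1)$ prime factors. Hence \eqref{prob} gives $\PP(\mathsf E_g)\asymp(mL)^{-2}$ and
\[ \PP(\mathsf E_g\cap\mathsf E_{g'})\ll(mL)^{-4}\gcd(n(g),n(g'),g\times g'). \]
The vector $g$ is primitive, and $g\times g'$ lies in the plane lattice $g^\perp$ of covolume $|g|$. Thus at most $O(|g|^3/d^2+|g|^2/d+1)$ vectors $g'\in\mathcal F$ satisfy $d\mid g\times g'$.

Call $(g,g')$ \emph{bad} if $\gcd(n(g),n(g'))>1$ or $\tau_g\tau_{g'}\in\mathcal Z$. Every element of $\SO(U)$ is a product of two reflections, so the second condition holds for only $O(L^5)$ pairs. With $Z:=\sum_g\PP(\mathsf E_g)$, these estimates give
\begin{equation}\label{bad}
\sum_{(g,g')\text{ bad}}\PP(\mathsf E_g\cap\mathsf E_{g'})\ll Z^2P^{-1/3}.
\end{equation}

Events with coprime moduli are independent, so \eqref{bad} bounds the variance of $\sum_g1_{\mathsf E_g}$. By \eqref{transfer}, we may insert the factor $Z^{-1}\sum_g1_{\mathsf E_g}(x)$ into our sum at a cost of $O(X^4P^{-1/6})$. Substitute $z=\rho_gx$. Then $G(z)=G(x)$ and $|z|\le H^{O(1)}X$. By Cauchy--Schwarz the resulting sum is
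\[ \ll\frac{H^{O(1)}X^2}Z\Big(\sum_{g,g'\in\mathcal F}\sum_{z\in V}(w\Phi)(\rho_g^{-1}z)\,(w\Phi)(\rho_{g'}^{-1}z)\Big)^{1/2}. \]

The condition $\rho_g^{-1}z\in\Z^6$ says that $n(g)\mid\langle\tau_{g_0}g,z\rangle$, and these events also satisfy \eqref{bad}. The bad pairs therefore contribute $H^{O(1)}X^4P^{-1/6}\le X^4/H$. For any other pair, return to the variable $x=\rho_g^{-1}z$ and take
\[ \gamma=\tau_g\tau_{g'},\qquad w'(x)=w(x)w(\gamma^{-1}x)1_{\mathsf E_g}(x). \]
The indicator of a subgroup of finite index is an average of characters, so $w'$ has complexity $H^2$. Choosing the pair with the largest sum completes the proof.
\end{proof}

\begin{lemma}\label{last}
Let $\lambda,\mu,\nu\in\Q^6$ span a nondegenerate three-dimensional space, let $c\in\Q$, and suppose that all of these have height at most $H$. Let $f:[X]\to[-1,1]$, $g:\Q\to[-1,1]$ and $g':\Q^2\to[-1,1]$. Then
\[ \sum_{x\in V}w(x)f[\lambda](x)\,g[c\lambda+\mu](x)\,g'(\langle\mu,x\rangle,\langle\nu,x\rangle)\ll X^4\big(H^{-1}+H^{O(1)}\|f\|_u\big). \]
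\end{lemma}

\begin{proof}
Take an orthogonal basis $v_1,\dots,v_6$ of height $H^{O(1)}$ whose integer span contains $\Z^6$, with $v_1,v_2,v_3$ spanning the given space. Write $x=\sum n_iv_i$. We may restrict the $n_i$ and the arguments of $g,g'$ to have size at most $X'=H^{O(1)}X$. The equation becomes $\sum d_in_i^2=N'$, with nonzero integers $d_i$ of size $H^{O(1)}$.

Expand $w$ in characters, at the cost of a factor $H$. It remains to bound $\int_\T|S_0S_4S_5S_6|$, where
\begin{align*}
S_0(\theta)&=\sum_{|n_1|,|n_2|,|n_3|\le X'}\Psi(n_1,n_2,n_3)\,e\Big(\sum_{i\le3}(\theta d_in_i^2+\phi_in_i)\Big),\\
S_i(\theta)&=\sum_{|n|\le X'}e(\theta d_in^2+\phi_in).
\end{align*}
Here $\Psi$ is the product of the factors involving $f,g,g'$, and the $\phi_i$ are real.

Let $P$ be a large power of $H$. Orthogonality and Hua's lemma give $\int|S_0|^2\ll X'^4\log X$ and $\int|S_5S_6|^2\ll X'^2\log X$. The set where $|S_4|\le X'/P$ therefore contributes $O(X^4/H)$.

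By Weyl's inequality, every other $\theta$ is within $P^{O(1)}/X^2$ of a rational with denominator $P^{O(1)}$. These $\theta$ have measure $P^{O(1)}/X^2$. For each of them we expand the cutoff and the quadratic phase in characters, obtaining $|S_0(\theta)|\le P^{O(1)}\|\hat\Psi\|_\infty$.

To bound $\hat\Psi$, use the coordinates $(a,b,b')=(\langle\lambda,x\rangle,\langle\mu,x\rangle,\langle\nu,x\rangle)$. These range over a subgroup of $(D^{-1}\Z)^3$, for some integer $D=H^{O(1)}$ with $cD\in\Z$. Expand the indicator of that subgroup in characters too. By Parseval,
\[ \sum_{b\in D^{-1}\Z}\Big|\sum_af(a)e(\phi a)g(ca+b)\Big|^2\le X^2\|f\|_u^2\sum_{b\in D^{-1}\Z}|g(b)|^2. \]
Cauchy--Schwarz now gives $\|\hat\Psi\|_\infty\ll H^{O(1)}X^3\|f\|_u$, and the lemma follows.
\end{proof}

From now on $U:=\spn(e_1,e_2,e_3)$, and
\[ s:=\lceil A\log\log X\rceil,\qquad T:=e^{s^{10}}. \]

\begin{proposition}\label{special}
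Let $\mathcal P$ be a fixed nonzero homogeneous polynomial on $U$. Let $F,G:[X]^3\to[-1,1]$, regarded as functions of $(x_1,x_2,x_3)$ and of $(x_4,x_5,x_6)$ respectively. Then there are $h\in U$ of height $T^{O(1)}$ with $Q(h)\mathcal P(h)\ne0$, and a weight $w$ of complexity $T^{O(1)}$, such that
\[ \sum_{x\in V}F(x)G(x)\ll e^{-s}X^4+T^{O(1)}X^2\Big|\sum_{x\in V}w(x)F(x)F(\tau_{e_3}\tau_hx)\Big|^{1/2}. \]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{gvn}, assuming Proposition \ref{special}]
Since $Q$ is not diagonal, we may relabel the variables so that $f:=f_3$ has the smallest norm and $U$ is not orthogonal to $\spn(e_4,e_5,e_6)$. Let $\ell_1,\dots,\ell_6$ be the dual basis, so that $\langle\ell_i,x\rangle=x_i$. Put
\[ \lambda:=\ell_3,\qquad\lambda':=\tau_h\tau_{e_3}\ell_3,\qquad a:=\langle\lambda,\lambda\rangle. \]
Strong regularity shows that $a\neq0$ and that $\spn(\ell_1,\ell_2)$ is nondegenerate. Each of the following holds for generic $h\in U$:
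\begin{enumerate}
\item $\ell_1,\ell_2,h$ span a nondegenerate three-dimensional space;
\item $h\notin\spn(\ell_1,\ell_2,\ell_3)$ and $\langle\lambda,h\rangle\ne0$;
\item $\langle\lambda,\lambda'\rangle\ne\pm a$.
\end{enumerate}
Indeed (1) holds at $h=e_3$, and (2) follows from our labelling. For (3), note that
\[ \langle\lambda,\lambda'\rangle=\langle\lambda,\tau_{e_3}\lambda\rangle-\langle\lambda,h\rangle\langle\tau_{e_3}\lambda,h\rangle/Q(h). \]
This is not constant, because $Q|_U$ is not a product of linear forms.

Choose $\mathcal P$ to enforce (1)--(3), and apply Proposition \ref{special} with $F=f_1\otimes f_2\otimes f_3$. The reflection $\tau_{e_3}$ fixes $\ell_1$ and $\ell_2$. Hence the four factors involving $f_1,f_2$ are invariant under translation by $U':=\spn(\ell_1,\ell_2,h)^\perp$. Lemma \ref{generic} removes them and leaves
\begin{equation}\label{four}
\sum_{V}w'\,f[\lambda]\,f[\lambda']\,f[\gamma\lambda]\,f[\gamma\lambda'],
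\end{equation}
where we may take $\gamma\in\SO(U')$ to be generic. Let $\bar\lambda,\bar\lambda'$ be the orthogonal projections of $\lambda,\lambda'$ to $U'$. By (2), $\bar\lambda\neq0$ and $\lambda\notin U'$.

\emph{Case 1: $\bar\lambda'=c\bar\lambda$.} Put $\mu:=\lambda'-c\lambda$, which is fixed by $\gamma$. Then \eqref{four} has the shape treated in Lemma \ref{last}, with $\nu=\gamma\lambda$. With $t:=\langle\lambda,\gamma\lambda\rangle$, the Gram determinant of $\lambda,\mu,\nu$ is
\[ (a-t)\big((a+t)\langle\mu,\mu\rangle-2\langle\lambda,\mu\rangle^2\big). \]
The function $t$ is not constant on $\SO(U')$. So the determinant is nonzero for generic $\gamma$ unless $\langle\mu,\mu\rangle=\langle\lambda,\mu\rangle=0$. In that event $a=\langle\lambda',\lambda'\rangle=c^2a$ and $\langle\lambda,\lambda'\rangle=ca$, contrary to (3). Thus Lemma \ref{last} applies.

\emph{Case 2: $\bar\lambda,\bar\lambda'$ are independent.} If $\gamma$ is generic with axis $v$, then $\gamma\lambda-\lambda$ and $\gamma\lambda'-\lambda'$ span $v^\perp\cap U'$. Since $\spn(\lambda,\lambda')\cap U'$ is at most a line, the four vectors in \eqref{four} are generically independent.

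The Gram determinant of $\lambda',\gamma\lambda,\gamma\lambda'$ is a polynomial in the two quantities $\langle\gamma^{-1}\lambda',\lambda\rangle$ and $\langle\gamma^{-1}\lambda',\lambda'\rangle$. It is not the zero polynomial, as the square of the second has coefficient $-a$. The two quantities are algebraically independent, because a level surface of a nondegenerate ternary form is not a cylinder. So this determinant is generically nonzero.

We may therefore apply Lemma \ref{generic} again, to $\spn(\lambda',\gamma\lambda,\gamma\lambda')^\perp$. This leaves $\sum_Vw''f[\lambda]f[\mu]$, where $\mu=\gamma'\lambda$ may be taken independent of $\lambda$. As $a\neq0$, some $\nu$ of bounded height completes $\lambda,\mu$ to a basis of a nondegenerate space. Lemma \ref{last} applies with $c=0$.

At each step take $H$ to be a sufficiently large power of its previous value, starting from $T$. At most three square roots are taken, so the original sum is $O(X^4(e^{-s}+T^{O(1)}\|f\|_u^{1/8}))$.
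\end{proof}

\section{Quaternions}\label{sec5}

The rest of the paper proves Proposition \ref{special}. Alongside $s$ and $T$ we use the parameters
\[ r:=s^6,\qquad j:=s^{11},\qquad B:=e^{5s},\qquad R:=B^{C_1},\qquad y:=e^{s^2},\qquad Y:=e^{s^9}, \]
where $C_1$ is a large constant. Note that $R=y^{o(1)}$, $(2y)^r=Y^{o(1)}$, $Y=T^{o(1)}$, $T^{1/j}=O(1)$ and $T^j=X^{o(1)}$.

Identify $U$ with the trace-zero part of a quaternion algebra over $\Q$, so that $Q|_U$ is a multiple of the reduced norm $\Nm$. An invertible quaternion $\alpha$ defines $\gamma_\alpha\in\SO(U)$ by $\gamma_\alpha u=\alpha u\alpha^{-1}$. Choose invertible anticommuting $\mathbf i,\mathbf j\in U$, orthogonal to $e_3$, with integral squares. Then $\mathbf{ij}\in\Q e_3$. Identify the order $\cO$ with basis $1,\mathbf i,\mathbf j,\mathbf{ij}$ with $\Z^4$. The coefficient of $\mathbf{ij}$ in $\alpha'\bar\alpha$ is
\[ \omega(\alpha,\alpha')=\alpha_0\alpha_3'-\alpha_3\alpha_0'+\alpha_1\alpha_2'-\alpha_2\alpha_1', \]
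a fixed multiple of $\tr(e_3\alpha'\bar\alpha)$. If it vanishes then $h:=e_3\alpha'\bar\alpha$ lies in $U$. Since $\gamma_h=-\tau_h$ on $U$, we then have
\begin{equation}\label{shape}
\gamma_{\alpha'}\gamma_\alpha^{-1}=\tau_{e_3}\tau_h.
\end{equation}

Enlarge $M$ so that, for good $p$, we have $\cO\otimes\Z_p\cong\operatorname{Mat}_2(\Z_p)$ and the trace-zero matrices form an orthogonal summand of $\Z_p^6$. Write $z_U$ for the component of $z$ in this summand. Then multiply $\mathbf i$ and $\mathbf j$ by a high power of $M$. This ensures that $\gamma_\alpha$ preserves $\Z_p^6$ whenever $\alpha\in\cO$ and $p\nmid\Nm\alpha$, whether or not $p$ is good.

A \emph{marked prime} is a pair $\fp=(p,t)$, where $p$ is good and $t$ is a line in $\F_p^2$. For a set $\fa$ of marked primes with distinct underlying primes, let $n_\fa$ be the product of those primes and put
\[ \cO_\fa:=\{\alpha\in\cO:\alpha t=0\text{ for all }(p,t)\in\fa\}. \]
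This lattice has index $n_\fa^2$. If $\Nm\alpha$ is a squarefree product of good primes, we mark each $p\mid\Nm\alpha$ by the kernel of $\alpha\bmod p$.

Say that $z\in\Z^6$ \emph{admits} $(p,t)$ if $z_U\bmod p$ is invertible and preserves $t$. By \eqref{prob} this has probability $p^{-1}+O(p^{-2})$. Any $z$ admits at most two markings of each prime. Say that $z$ admits $\alpha$ if it admits all the marked primes of $\alpha$. In that case $\gamma_\alpha z$ lies in $\Z^6$ and admits $\bar\alpha$. To check this at $p$ we may take $\alpha=\operatorname{diag}(p,1)$, and then conjugation sends $\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$ to $\left(\begin{smallmatrix}a&pb\\c/p&-a\end{smallmatrix}\right)$.

Call the primes in $[y,2y]$ \emph{small}. Let $k$ be their number, and let $S\asymp k/y\asymp s^{-2}$ be the sum of their reciprocals. Put $S_i:=S^i/i!$. For $i\le r$, the sum of $1/n$ over products $n$ of $i$ distinct small primes is $\asymp S_i$. The degree of our graph will be governed by
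\begin{equation}\label{Delta}
\Delta:=\binom rsS_s\ge(rS/s^2)^s\ge s^s.
\end{equation}

Fix a small cube $\Omega\subset\R^4$ centred at the quaternion $1$, on which $\Nm\asymp1$. Lemma \ref{radon} will supply a set $\cG$ of primitive vectors in $T\Omega$ which omits only $O(T^4Y^{-1/8})$ of them. Define
\[ \cA:=\{\alpha\in\cG:\Nm\alpha=p\,p_1\cdots p_r,\ \ p_i\text{ distinct small primes},\ p\text{ prime}\}. \]
We call $p\ge T^2/Y$ the \emph{large} prime of $\alpha$. Put $Z:=|\cA|/T^2$, and let $\cA(z)$ be the set of $\alpha\in\cA$ admitted by $z$. Then $\E|\cA(z)|\asymp Z$.

\begin{lemma}\label{vertices}
\begin{enumerate}
\item We have $Z\gg T^2S_r/\log T$.
\item If $\alpha,\alpha'\in\cA$ have the same large marked prime, then $\alpha'\in\Q\,\epsilon\alpha$ for some $\epsilon\in\cO$ with $|\epsilon|\le Y$. In particular each large marked prime belongs to $O(Y^4)$ elements of $\cA$.
\item The number $d(x)$ of $\alpha\in\cA$ such that $x$ admits $\bar\alpha$ has mean $\asymp Z$ and variance $O(Z^2y^{-1/2})$.
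\end{enumerate}
\end{lemma}

\begin{proof}
(1) The smoothly weighted number of representations of $n$ by a fixed nonsingular quaternary form equals the Hardy--Littlewood main term plus $O(n^{3/4+\varepsilon})$; see \cite[Theorem 4]{hb}. For $\Nm$ and squarefree $n\equiv1\pmod{8M}$, the singular series is $\gg1$. So, for a small $c>0$, each such $n\in[T^2,(1+c)T^2]$ is the norm of $\gg T^2$ points of $T\Omega$, all of them primitive. Summing over $p_1,\dots,p_r$ and $p$ gives $\gg T^4S_r/\log T$ points. Since $S_r=Y^{-o(1)}$, almost all of these lie in $\cG$.

(2) Modulo $p$ the image of $\bar\alpha$ is the kernel of $\alpha'$. So we may take $\epsilon=\alpha'\bar\alpha/p$.

(3) Only pairs with non-coprime norms contribute to the variance. Condition on $x$ admitting $\bar\alpha$. By the argument for (2), $x$ admits $O(Y^4)$ elements $\bar\alpha'$ with the same large prime. For the other $\alpha'$, let $n'$ be the product of the small primes, of which $i\ge1$ divide $\Nm\alpha$. The expected number of admitted markings of $n'$ is $O(2^i)$. For each marking there are $O(T^4/n'^2)$ candidates for $\bar\alpha'$, and the large prime of each is admitted with probability $O(n'/T^2)$. The conditional expectation is therefore
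\[ \ll Y^4+T^2\sum_{i\ge1}\binom ri(2/y)^iS_{r-i}\ll T^2S_r\frac{r^2}{Sy}\ll Zy^{-1/2}.\qedhere \]
\end{proof}

A \emph{core} is a set $\fc$ of $r-s$ small marked primes with distinct underlying primes. Each $\alpha\in\cA$ lies in $\cO_\fc$ for exactly $\binom rs$ cores.

\begin{proposition}\label{matrices}
There are real symmetric matrices $K,K^+$ indexed by $\cA$, with entries $O(B^2)$, having the following properties.
\begin{enumerate}
\item If $K(\alpha,\alpha')\ne0$ then $\omega(\alpha,\alpha')=0$ and $\mathcal P(e_3\alpha'\bar\alpha)\ne0$.
\item For all $\xi:\cA\to\R$,
\[ \xi^{\mathsf T}K^+\xi\gg T^{-2}\sum_\fc n_\fc\Big(\sum_{\alpha\in\cO_\fc}\xi(\alpha)\Big)^2. \]
\item If $D_z$ is the principal submatrix of $K-K^+$ indexed by $\cA(z)$, then
\[ (\E\|D_z\|^{2j})^{1/2j}\ll8^s\Delta/B. \]
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{special}, assuming Proposition \ref{matrices}]
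Put $\xi_z(\alpha):=1_{\cA(z)}(\alpha)F(\gamma_\alpha z)$. The rotations $\gamma_\alpha$ are bounded, so $\xi_z=0$ whenever $G(z)\neq0$ and $|z|$ exceeds a suitable multiple of $X$. Choose a fixed smooth compactly supported $\phi:\R^6\to[0,1]$ with $\phi(z/X)=1$ in the remaining range. Write $\sum'_z$ for a sum over $z\in V$ weighted by $\phi(z/X)$.

By Lemma \ref{vertices}(3) and \eqref{transfer}, we may insert $d(x)/\E d$ into the sum to be estimated. Substituting $x=\gamma_\alpha z$, which leaves $G$ unchanged, gives
\begin{equation}\label{insert}
\sum_{x\in V}F(x)G(x)\ll X^4y^{-1/4}+\frac1Z{\sum_z}'\Big|\sum_\alpha\xi_z(\alpha)\Big|.
\end{equation}

We have $\binom rs\sum_\alpha\xi_z(\alpha)=\sum_\fc\sum_{\alpha\in\cO_\fc}\xi_z(\alpha)$, where $\fc$ runs over the cores admitted by $z$. By \eqref{transfer}, the sum of $1/n_\fc$ over these $\fc$ and over $z$ is $O(X^4S_{r-s})$. Also $S_{r-s}=\binom rs^2S_r/\Delta$. So Cauchy--Schwarz, property (2) and Lemma \ref{vertices}(1) give
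\begin{equation}\label{cs}
\Big({\sum_z}'\Big|\sum_\alpha\xi_z(\alpha)\Big|\Big)^2\ll\frac{X^4Z\log T}\Delta{\sum_z}'\xi_z^{\mathsf T}K^+\xi_z.
\end{equation}

The function $z\mapsto\tr D_z^{2j}$ is nonnegative. It is a sum of $T^{O(j)}$ terms of size $T^{O(j)}$, each periodic to a modulus $T^{O(j)}$, so \eqref{transfer} applies to it. We also have $\|D_z\|^{2j}\le\tr D_z^{2j}\le T^4\|D_z\|^{2j}$. Using property (3), H\"older's inequality and $T^{1/j}=O(1)$, we obtain
\[ {\sum_z}'|\xi_z^{\mathsf T}(K-K^+)\xi_z|\le{\sum_z}'\|D_z\|\,|\cA(z)|\ll\frac{8^s\Delta}BX^4Z. \]
Replacing $K^+$ by $K$ in \eqref{cs} thus costs $X^4(8^s\log T/B)^{1/2}\ll e^{-s}X^4$ in \eqref{insert}.

Finally, expand $\sum'_z\xi_z^{\mathsf T}K\xi_z$ and select the pair $(\alpha,\alpha')$ making the largest contribution. Substitute $x=\gamma_\alpha z$ and use \eqref{shape} and property (1). The conditions that $z$ be integral and admit $\alpha,\alpha'$ are congruence conditions on $x$ to a modulus $T^{O(1)}$. Together with $\phi(\gamma_\alpha^{-1}x/X)$, they form a weight of complexity $T^{O(1)}$.
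\end{proof}

\section{Random principal submatrices}\label{sec6}

Condition on $z$ modulo all the small primes. Let $\cV$ be the set of $\alpha\in\cA$ whose small marked primes are all admitted. Every bound from now on is uniform in this conditioning.

For a large marked prime $\fp$, let $P_\fp$ be the coordinate projection of $\ell^2(\cV)$ onto $\cV\cap\cO_\fp$. Let $P_p$ be the sum of the $P_\fp$ over the markings of $p$ admitted by $z$, of which there are at most two. The random matrices $P_p$ are independent, and $P:=\sum_pP_p$ is the projection onto $\cA(z)$. Write $\Pi:=\E P$, a diagonal matrix with entries $\pi(\alpha)$.

\begin{lemma}\label{sample}
For every symmetric matrix $D$ indexed by $\cV$,
\[ (\E\|PDP\|^{2j})^{1/2j}\ll\|\Pi^{1/2}D\Pi^{1/2}\|+j^{1/2}\max_\fp\|P_\fp D\Pi^{1/2}\|+j\max_{\fp,\fp'}\|P_\fp DP_{\fp'}\|. \]
\end{lemma}

\begin{proof}
We use the matrix Rosenthal inequality \cite[Theorem A.1]{cgt}. It implies that if $X_i$ are independent positive semidefinite matrices of dimension at most $e^{j/2}$, with $\|X_i\|\le L$ always, then $(\E\|\sum X_i\|^j)^{1/j}\ll\|\sum\E X_i\|+jL$. Taking $X_p=EP_pE^{\mathsf T}$ for a fixed matrix $E$, we obtain
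\begin{equation}\label{ros}
(\E\|EP\|^{2j})^{1/2j}\ll\|E\Pi^{1/2}\|+j^{1/2}\max_\fp\|EP_\fp\|.
\end{equation}

The block-diagonal part $\sum_pP_pDP_p$ is bounded by the last term in the lemma. The remainder of $PDP$ is four times the average of $\sum_{p\in\mathcal S,\,p'\notin\mathcal S}P_pDP_{p'}$ over all sets $\mathcal S$ of large primes. For fixed $\mathcal S$, this has the law of a submatrix of $PDP'$, where $P'$ is an independent copy of $P$.

Apply \eqref{ros} to $P'$. This leaves $\|PD\Pi^{1/2}\|+j^{1/2}\max_\fp\|PDP_\fp\|$. Now apply \eqref{ros} to $P$ in each term. Taking the maximum outside the expectation costs a factor $T^{O(1/j)}=O(1)$.
\end{proof}

\section{The symplectic equation}\label{sec7}

This section concerns only the form $\omega$ on $\Z^4$. By a \emph{plane} we mean a primitive sublattice of rank two. There are $O(H^4)$ planes of covolume at most $H$, and $O(H^3)$ of them are isotropic for $\omega$. Indeed, their Pl\"ucker vectors are integer zeros of nonsingular quadratic forms in six and five variables respectively.

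Let $\mathfrak M\subset\T$ be the set of points within $Y/T^2$ of a rational with denominator at most $Y$. For $\rho:\T\to\R$ write $\hat\rho(m):=\int\rho(\theta)e(\theta m)\,d\theta$.

\begin{lemma}\label{radon}
There is a set $\cG$, consisting of all but $O(T^4Y^{-1/8})$ of the primitive vectors in $T\Omega$, with the following properties.
\begin{enumerate}
\item For $\alpha\in\cG$, the lattice $\alpha^\omega:=\{\alpha'\in\Z^4:\omega(\alpha,\alpha')=0\}$ has a basis of vectors of length $O(T^{1/2})$.
\item Suppose that $\rho:\T\to[-1,1]$ vanishes on $\mathfrak M$, and that $|\hat\rho(m)|\le T^{-2}Y^{-1}$ for $|m|\ge T^2Y^{-1/4}$. Then the matrix $\hat\rho(\omega(\alpha,\alpha'))$ on $\cG\times\cG$ has norm $O(T^2Y^{-1/16})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The dual of $\alpha^\omega$ is isometric to the projection of $\Z^4$ orthogonal to $\alpha$. So (1) holds unless $\alpha$ lies in a plane of covolume at most $T^{1/2}$. This excludes $O(T^{7/2})$ vectors.

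Put $L:=Y^{1/4}$ and $H:=T/L$. Let $m(x,h)$ be the measure of the set of $(\eta,\theta)\in\T\times(\T\setminus\mathfrak M)$ for which $\eta x+\theta h$ is within $1/T$ of some $u\in\Z^4$. We claim that
\begin{equation}\label{mean}
\sum_{x\in T\Omega\text{ primitive}}\ \sum_{|h|\le2H}m(x,h)\ll T^4L^{-4}.
\end{equation}
The terms with $h=0$ contribute $O(T^3)$. Otherwise $x,h$ generate a sublattice, of index $c$ say, in a plane $\Gamma$ of covolume $\delta=|x\wedge h|/c$. Each class of $u$ modulo $\Gamma$ contributes $O(T^{-2}\delta^{-1})$ to $m(x,h)$.

If $u\in\Gamma$ then $\theta$ is within $O(1/|x\wedge h|)$ of $c^{-1}\Z$. Since $\theta\notin\mathfrak M$, either $c>Y$ or $|x\wedge h|\ll T^2/Y$. In both cases $\delta\ll T^2/Y$. A given $\Gamma$ arises from $O((T^2/\delta)^2)$ pairs $(x,h)$. These terms therefore contribute $\ll\sum_\Gamma T^2\delta^{-3}\ll T^4/Y$.

For the other classes, note that the projection of $\Z^4$ orthogonal to $\Gamma$ is a rotated copy of $\delta^{-1}(\Gamma^\perp\cap\Z^4)$. Here $\perp$ refers to the Euclidean structure. These classes thus correspond to nonzero integer vectors $v\perp x,h$ with $|v|\le\delta/T\ll H$, and each contributes $O(T^{-3}|v|^{-1})$. Write $v=gv_0$ with $v_0$ primitive. There are $O(T^3H^3/|v_0|^2)$ pairs $(x,h)$ orthogonal to $v_0$. The total is
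\[ \ll H^3\sum_{g\ge1}\frac1g\sum_{0<|v_0|\ll H/g}|v_0|^{-3}\ll H^4, \]
which proves \eqref{mean}. Exclude from $\cG$ the $O(T^4L^{-1/2})$ vectors $x$ with $\sum_hm(x,h)>L^{-7/2}$.

To prove (2), let $\xi$ be supported on $\cG$ and divide $T\Omega$ into cubes $\mathcal C$ of side $H$. For a given $\alpha'\in T\Omega$, only $O(L^3)$ cubes contain a point with $|\omega(\alpha,\alpha')|<T^2/L$. The other cubes contribute $O(T^2/Y)$ to the norm. Take a Schwartz function $\Phi\ge1_\Omega$ with Fourier transform supported in the unit ball. By Cauchy--Schwarz, it remains to estimate
\[ L^3\sum_{\mathcal C}\sum_{\alpha'\in\Z^4}\Phi(\alpha'/T)\Big|\sum_{\alpha\in\mathcal C}\xi(\alpha)\hat\rho(\omega(\alpha,\alpha'))\Big|^2. \]
By Poisson summation in $\alpha'$, the coefficient of $\xi(\alpha_1)\overline{\xi(\alpha_2)}$ here is $O(L^3T^4m(\alpha_1,\alpha_1-\alpha_2))$. Schur's test bounds the whole expression by $O(T^4L^{-1/2}\|\xi\|^2)$.
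\end{proof}

Fix a nonzero smooth $\psi\ge0$ supported in $[1,2]$, and define
\[ W(\alpha,\alpha'):=B\,\frac{|\alpha|^2|\alpha'|^2}{T^4}\sum_{b\mid\alpha\wedge\alpha'}\psi\Big(\frac{B|\alpha\wedge\alpha'|}{bT^2}\Big)\qquad(\alpha,\alpha'\in\Z^4\cap T\Omega). \]
Only positive integers $b\ll B$ contribute, so $W\ll B^2$. Each term is a function periodic modulo $b$, times a smooth function of $(\alpha,\alpha')/T$ with derivatives $B^{O(1)}$. Fourier expansion therefore shows that entrywise multiplication by $W$ increases operator norms by a factor of at most $B^{O(1)}$. Products of kernels below are always entrywise.

\begin{lemma}\label{clique}
Let $\mathbf J$ be the all-ones matrix and $\mathbf I$ the identity. There is a constant $c_0>0$ such that, on $\cG\times\cG$,
\[ W1_{\omega=0}\succeq c_0T^{-2}\mathbf J-O(T^2/B)\,\mathbf I. \]
\end{lemma}

\begin{proof}
Let $\Gamma$ run over all isotropic sublattices of rank two, primitive or not. Put $\psi_\Gamma:=\psi(B\operatorname{covol}(\Gamma)/T^2)$. A plane has $\sum_{d\mid n}d$ sublattices of index $n$, so $\sum_\Gamma\psi_\Gamma\ll(T^2/B)^3$. Define
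\[ E(\alpha,\alpha'):=\sum_{\Gamma\ni\alpha,\alpha'}\psi_\Gamma,\qquad t(\alpha):=E(\alpha,\alpha). \]
By Cauchy--Schwarz, $E\succeq tt^{\mathsf T}/\sum_\Gamma\psi_\Gamma$.

The lattices $\Gamma$ containing $\alpha\in\cG$ correspond to pairs $\pm v$ of nonzero vectors in $\alpha^\omega/\Z\alpha$. Projected orthogonally to $\alpha$, this lattice has covolume $1$, and $\operatorname{covol}\Gamma=|\alpha||v|$. By Lemma \ref{radon}(1), there is a constant $c_\psi>0$ such that
\[ t(\alpha)=c_\psi T^4B^{-2}|\alpha|^{-2}\big(1+O(BT^{-1/2})\big). \]

Now let $\alpha\ne\alpha'$ in $\cG$ satisfy $\omega(\alpha,\alpha')=0$. Since $\alpha$ is primitive, exactly one $\Gamma$ contains $\Z\alpha+\Z\alpha'$ with index $b$ if $b\mid\alpha\wedge\alpha'$, and none does otherwise. Hence $BT^{-4}|\alpha|^2|\alpha'|^2E(\alpha,\alpha')$ equals $W1_{\omega=0}$ off the diagonal. On the diagonal it is $O(T^2/B)$, while $W=0$. The lemma follows.
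\end{proof}

Fix a smooth even $\varphi$ with $1_{[-1,1]}\le\varphi\le1_{[-2,2]}$. The major arc approximation to $1_{m=0}$ is
\[ \kappa(m):=\sum_{q\le R}\ \sum_{a\in(\Z/q\Z)^*}e(am/q)\int_\R\varphi(\beta T^2/R)e(\beta m)\,d\beta. \]
We need to compare the two on sublattices. For $I\le\Z^4$ of index at most $Y^{1/100}$, put $\nu_I:=T^4/[\Z^4:I]$. Divide $T\Omega$ into $J^4$ equal cubes $\mathcal C$, where $J:=\lceil Y^{10}\rceil$. For $\xi$ supported on $I\cap T\Omega$, set
\[ u_q(\xi)^2:=\frac{J^4}{\nu_I}\sum_{\mathcal C}\sum_\chi\Big|\sum_{\alpha\in\mathcal C}\xi(\alpha)\chi(\alpha)\Big|^2, \]
where $\chi$ runs over the characters of $I$ of order exactly $q$. Distinct characters of order at most $Y$ have correlation $O(Y^{O(1)}/T)$ on each $I\cap\mathcal C$. Hence
\begin{equation}\label{bessel}
\sum_{q\le Y}u_q(\xi)^2\ll\|\xi\|^2.
\end{equation}

\begin{lemma}\label{local}
Let $I,I'\le\Z^4$ have index at most $Y^{1/100}$, and let $n\le Y^{1/100}$ have no prime factor up to $R$. Suppose that $\omega/n$ is an integral pairing on $I\times I'$ with elementary divisors $1,1,d,d$. Let $\xi,\xi'$ be supported on $I\cap\cG$ and $I'\cap\cG$ respectively. Suppose that each point of either support maps the other lattice onto $\Z$ under this pairing. Then
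\begin{multline*}
\xi^{\mathsf T}\big(1_{\omega=0}-n\kappa(\omega)\big)\xi'\ll\frac{n\sqrt{\nu_I\nu_{I'}}}{T^2}\Big(Y^{-1/20}\|\xi\|\|\xi'\|\\
+\sum_{q\le Y}\varepsilon_q\frac{(q,d)}q\min\big(u_q(\xi)\|\xi'\|,\ \|\xi\|u_q(\xi')\big)\Big),
\end{multline*}
where $\varepsilon_q=1/R$ for $q\le R$, and $\varepsilon_q=1$ otherwise.
\end{lemma}

\begin{proof}
Put
\[ \kappa'(m):=n1_{n\mid m}\sum_{q\le Y}\ \sum_{a\in(\Z/q\Z)^*}e\Big(\frac{am}{qn}\Big)\int\varphi(\beta T^2/Y)e(\beta m)\,d\beta. \]
Then $1_{m=0}-\kappa'(m)=\hat\rho(m)$, where $1-\rho$ is a sum of disjoint bumps. These are centred at the points $\theta$ for which $n\theta$ has denominator at most $Y$. Lemma \ref{radon}(2) applies to $\rho$. So we may replace $1_{\omega=0}$ by $\kappa'(\omega)$, with an error covered by the first term.

Since $n$ is coprime to every $q\le R$, on $I\times I'$ we have
\begin{equation}\label{diff}
\kappa'(\omega)-n\kappa(\omega)=n\sum_{q\le Y}\sum_a\int\varphi_q(\beta)\,e\Big(\frac{a\omega}{qn}+\beta\omega\Big)d\beta.
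\end{equation}
Here $|\varphi_q|\le1$ and $\varphi_q$ is supported in $|\beta|\le2Y/T^2$. If $q\le R$, it also vanishes for $|\beta|\le R/T^2$. Replace $e(\beta\omega)$ on $\mathcal C\times\mathcal C'$ by its value at the centres of the cubes. The pointwise error is $O(Y^{-9})$, which is acceptable.

The resulting $J^4\times J^4$ matrix is a tensor product of four matrices of the form $e(\pm\beta xx')$, with $x,x'$ in equally spaced grids. By the large sieve \cite[Theorem 7.7]{ik}, its norm is $O(J^4(1+T^2|\beta|)^{-2})$.

Each $\alpha'$ in the support of $\xi'$ induces a character $e(a\omega(\cdot,\alpha')/qn)$ of $I$ of order exactly $q$. A given character is induced by $O(\nu_{I'}J^{-4}(q,d)^2q^{-4})$ points of $I'\cap\mathcal C'$. Grouping the $\alpha'$ by character and applying Cauchy--Schwarz, we bound the bilinear form belonging to $(q,a,\beta)$ by
\[ \ll\sqrt{\nu_I\nu_{I'}}\ \frac{(q,d)}{q^2(1+T^2|\beta|)^2}\,u_q(\xi)\|\xi'\|. \]
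The same holds with the roles of $\xi$ and $\xi'$ exchanged. Inserting these bounds in \eqref{diff} proves the lemma.
\end{proof}

\section{Construction of the matrices}\label{sec8}

We now prove Proposition \ref{matrices}. The first step transfers the positivity in Lemma \ref{clique} to the sparse lattices $\cO_\fa$. Put
\[ \mathsf k:=T^2\,W\kappa(\omega)-c_0\mathbf J. \]

\begin{lemma}\label{plus}
There is a positive semidefinite kernel $\mathsf k^+$ on $\cG$, with entries $O(y)$, which has the following property. Let $I=\cO_\fa$ and $I'=\cO_{\fa'}$, where $\fa,\fa'$ each consist of $r$ small marked primes. Then $\mathsf k-\mathsf k^+$ has norm $O(\sqrt{\nu_I\nu_{I'}}/B)$ on $(I\cap\cG)\times(I'\cap\cG)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{local} with both lattices equal to $\Z^4$ and $n=d=1$. By \eqref{bessel}, $1_{\omega=0}-\kappa(\omega)$ has norm $O(T^2R^{-1/2})$ on $\cG$. If $C_1$ is large, Lemma \ref{clique} then gives $T^{-4}\mathsf k\succeq-O(1/B)\mathbf I$ on $\cG$.

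Divide $T\Omega$ into $R^{O(1)}$ sufficiently small equal cubes. Intersect each with each residue class to each modulus at most $R^2$, and let $\mathbf g(\alpha)$ be the column vector of the indicator functions of these sets. There is a symmetric matrix $\mathbf M$, with dimension and norm $R^{O(1)}$, such that
\[ \mathsf k(\alpha,\alpha')=\mathbf g(\alpha)^{\mathsf T}\mathbf M\,\mathbf g(\alpha')+O(1/B) \]
pointwise. With $\Sigma_0:=T^{-4}\sum_{\alpha\in\cG}\mathbf g(\alpha)\mathbf g(\alpha)^{\mathsf T}$, it follows that $\Sigma_0^{1/2}\mathbf M\Sigma_0^{1/2}\succeq-O(1/B)\mathbf I$.

Let $\Sigma:=\Sigma_0+y^{-1/2}\mathbf I$. Then $\|\Sigma^{1/2}-\Sigma_0^{1/2}\|\le y^{-1/4}$, so the same inequality holds with $\Sigma$ in place of $\Sigma_0$. For a suitable constant $C$, the kernel
\[ \mathsf k^+(\alpha,\alpha'):=\mathbf g(\alpha)^{\mathsf T}\big(\mathbf M+CB^{-1}\Sigma^{-1}\big)\mathbf g(\alpha') \]
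is therefore positive semidefinite. Its entries are $O(R^{O(1)}y^{1/2})$.

Let $\Sigma_I:=\nu_I^{-1}\sum\mathbf g(\alpha)\mathbf g(\alpha)^{\mathsf T}$, summed over the $\alpha\in I\cap T\Omega$ which are primitive in $\Z^4$. Detect primitivity by M\"obius inversion over $t\mid\alpha$. The terms with $t<y$ are independent of $I$ up to a negligible error, since all the moduli involved are coprime to $[\Z^4:I]$. A term with $y\le t\le Y$ is $O(t^{-2})$, and the terms with $t>Y$ total $O(Y^{-2})$. Hence $\Sigma_I$ and $\Sigma_0$ agree entrywise to within $O(1/y)$, and so $\Sigma_I\preceq\Sigma$.

Consequently the matrix with columns $\Sigma^{-1/2}\mathbf g(\alpha)$, $\alpha\in I\cap\cG$, has norm at most $\nu_I^{1/2}$. The same holds for $I'$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{matrices}]
If $\alpha\in\cA\cap\cO_\fc$, call the set $\fe$ of its other $s$ small marked primes its \emph{petal}. Two petals are \emph{coprime} if $(n_\fe,n_{\fe'})=1$. Call a pair with $\omega(\alpha,\alpha')=0$ \emph{exceptional} if, in one of its two orders,
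\[ \mathcal P(e_3\alpha'\bar\alpha)=0\qquad\text{or}\qquad\omega(\alpha,\epsilon\alpha')=0\ \text{ for some }\epsilon\in\cO\setminus\Z,\ |\epsilon|\le Y. \]
On $\cA\cap\cO_\fc$, let $K_\fc$ equal $W1_{\omega=0}$ on the non-exceptional pairs with coprime petals, and $0$ elsewhere. On the same set let $K_\fc^+:=n_\fc T^{-2}(c_0\mathbf J+\mathsf k^+)$. Put
\[ K:=\sum_\fc K_\fc,\qquad K^+:=\sum_\fc K_\fc^+. \]
At most one core contributes to each entry of $K$, and the entries of $K^+$ are at most $Y/T^2$ in size. Properties (1) and (2) are immediate. For (3) we restrict all matrices to $\cV$ and apply Lemma \ref{sample}.
\medskip

\textbf{Step 1: the lattices.} Fix a core $\fc$. At most $\cE:=(2k)^s/s!$ petals occur in $\cV$, and any given prime occurs in at most $\cE s/k$ of them. Each lattice $I=\cO_{\fc\cup\fe}$ has $\nu_I\le\nu:=T^4/(n_\fc y^s)^2$. Put $\Theta:=n_\fc T^{-2}\cE\nu$. On $\cV\cap\cO_\fc$ we have $\pi(\alpha)\ll n_\fc(2y)^s/T^2$, and so
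\begin{equation}\label{scale}
\pi(\alpha)\,\Theta\ll(4k/y)^s/s!\le8^sS_s.
\end{equation}

For coprime petals, we check that Lemma \ref{local} applies to $I=\cO_{\fc\cup\fe}$ and $I'=\cO_{\fc\cup\fe'}$, with $n=n_\fc$, $d=n_\fe n_{\fe'}$, and functions supported on $\cA$. At a marked prime, the corresponding lattice is $\operatorname{Mat}_2(\Z_p)\delta$ for some $\delta$ of determinant $p$. We have
\[ \omega(\beta\delta,\beta'\delta)=p\,\omega(\beta,\beta'),\qquad\omega(\alpha,\beta'\delta)=\omega(\alpha\bar\delta,\beta'). \]
Thus $\omega/n$ is unimodular except at the primes of $d$, where it has type $(1,1,p,p)$. Now let $\alpha\in\cA\cap I$. At a prime of $\fc$ we have $\alpha=\beta\delta$ with $\beta$ invertible. At a prime of $\fe'$ the matrix $\alpha$ is invertible, so $\alpha\bar\delta$ is primitive. At all other primes $\alpha$ is primitive and $I'$ is the full lattice. Hence $\omega(\alpha,I')=n\Z$, and the same holds with the roles reversed.
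\medskip

\textbf{Step 2: one core.} We claim that $\|K_\fc-K_\fc^+\|\ll\Theta/B$ on $\cV\cap\cO_\fc$. Let $\mathbf 1'$ be the indicator of pairs with coprime petals. Then
\begin{multline*}
K_\fc-K_\fc^+=\big(K_\fc-\mathbf 1'W1_{\omega=0}\big)+W\mathbf 1'\big(1_{\omega=0}-n_\fc\kappa(\omega)\big)\\
-(1-\mathbf 1')\,n_\fc W\kappa(\omega)+n_\fc T^{-2}(\mathsf k-\mathsf k^+).
\end{multline*}

The first term is supported on exceptional pairs. Fix $\alpha$. The map $\alpha'\mapsto\beta=\alpha'\bar\alpha$ identifies $\alpha^\omega\otimes\Q$ with the hyperplane $\tr(e_3\beta)=0$. This hyperplane is stable under conjugation, and multiplication by $e_3$ maps it onto $U$. The linear form $\tr(e_3\epsilon\beta)$ does not vanish identically on it when $\epsilon\notin\Q$. So the exceptional $\alpha'$ lie on $O(Y^4)$ proper subvarieties of bounded degree. By Lemma \ref{radon}(1), each contains $O(T^{3/2})$ points of $\alpha^\omega\cap T\Omega$. Since $\Theta\ge T^2/Y$, Schur's test shows that the first term is acceptable.

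The third term has entries $O(n_\fc R^{O(1)}T^{-2})$, and each of its rows meets at most $\cE s^2/k$ petals. It too is acceptable by Schur's test. The fourth term is acceptable by Lemma \ref{plus}, summed over pairs of petals.

For the second term, take unit vectors $\xi,\xi'$ and split them according to petals. Sum the bound of Lemma \ref{local} over coprime pairs $(\fe,\fe')$. By \eqref{bessel}, the first error and the terms with $(q,d)=1$ contribute $O(\Theta R^{-1/2})$.

Next consider the terms with $(q,n_{\fe'})>1$. For a given $q\le Y$, at most $\cE s\log Y/k$ petals $\fe'$ qualify. Also $\sum_q(q,d)^2/q^2\ll4^s$. Cauchy--Schwarz in $(\fe,\fe',q)$ and \eqref{bessel} give
\[ \sum_{\substack{\fe,\fe',q\\(q,n_{\fe'})>1}}u_q(\xi_\fe)\cdot\frac{(q,d)}q\|\xi'_{\fe'}\|\ll\Big(\frac{\cE s\log Y}k\Big)^{1/2}(\cE4^s)^{1/2}\ll\cE y^{-1/3}. \]
The terms with $(q,n_\fe)>1$ are treated in the same way, using the other entry of the minimum. Thus $\mathbf 1'(1_{\omega=0}-n_\fc\kappa(\omega))$ has norm $O(\Theta R^{-1/2})$. Multiplication by $W$ costs $B^{O(1)}$, so the claim follows if $C_1$ is large.

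Each vertex lies in $\binom rs$ of the lattices $\cO_\fc$. The claim and \eqref{scale} therefore give
\begin{equation}\label{first}
\|\Pi^{1/2}(K-K^+)\Pi^{1/2}\|\ll8^s\Delta/B.
\end{equation}

\textbf{Step 3: rows and blocks.} By Lemma \ref{vertices}(2), each $P_\fp$ has rank $O(Y^4)$. Since the entries of $K^+$ and of $\Pi$ are $O(Y/T^2)$, both $P_\fp K^+\Pi^{1/2}$ and $P_\fp K^+P_{\fp'}$ have Hilbert--Schmidt norm at most $1$.

Suppose that $K(\alpha,\alpha')$ and $K(\alpha,\alpha'')$ are both nonzero, where $\alpha'\ne\alpha''$ have the same large marked prime. By Lemma \ref{vertices}(2), $\alpha''\in\Q\,\epsilon\alpha'$. Here $\epsilon\notin\Z$, because distinct points of $\cG$ are not proportional. Then $(\alpha,\alpha')$ is exceptional, a contradiction.

It follows that $P_\fp KP_{\fp'}$ has at most one nonzero entry in each row and column, so its norm is $O(B^2)$. It also follows that the rows of $P_\fp K\Pi^{1/2}$ have disjoint supports. Hence
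\[ \|P_\fp K\Pi^{1/2}\|^2\le\max_\alpha\sum_{\alpha'}\pi(\alpha')K(\alpha,\alpha')^2. \]

Fix $\alpha$, one of its cores $\fc$, and a petal $\fe'$ coprime to its own. By Step 1, the lattice $\alpha^\omega\cap I'$ has covolume $[\Z^4:I']\,|\alpha|/n_\fc$. By Lemma \ref{radon}(1) it has a basis of vectors of length $O(YT^{1/2})$. It therefore has $O(n_\fc\nu/T^2)$ points in $T\Omega$. Summing over $\fe'$ and $\fc$ and using \eqref{scale}, we obtain $\|P_\fp K\Pi^{1/2}\|^2\ll B^48^s\Delta$.

Lemma \ref{sample} and \eqref{first} now give, conditionally on the small primes,
\[ (\E\|D_z\|^{2j})^{1/2j}\ll\frac{8^s\Delta}B+j^{1/2}B^2(8^s\Delta)^{1/2}+jB^2. \]
By \eqref{Delta}, $\Delta$ exceeds every fixed power of $B$, so the first term dominates. Averaging the $2j$th power over the conditioning proves (3).
\end{proof}

This completes the proof of Proposition \ref{special}, and with it the proofs of Theorems \ref{gvn} and \ref{main}.

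\end{document}
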